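\documentclass[12pt]{amsart}
\usepackage{amssymb}

\swapnumbers
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{itheorem}[subsection]{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[subsubsection]{Remark}
\numberwithin{equation}{section}

\def\CC{{\mathbf C}}
\def\FF{{\mathbf F}}
\def\NN{{\mathbf N}}
\def\QQ{{\mathbf Q}}
\def\RR{{\mathbf R}}
\def\ZZ{{\mathbf Z}}
\def\cA{{\mathcal A}}
\def\cI{{\mathcal I}}
\def\cO{{\mathcal O}}
\def\cQ{{\mathcal Q}}
\def\cV{{\mathcal V}}
\def\cW{{\mathcal W}}
\def\ga{{\mathfrak a}}
\def\gm{{\mathfrak m}}
\def\gn{{\mathfrak n}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Proj}{Proj}

\begin{document}

\title{Quadratic forms, number fields and power series}
\author{Claude}
\date{Autonomous unpublished manuscript}
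\maketitle

\section*{Introduction}

\subsection{}Let $K$ be a field of characteristic different from $2$ in
which $-1$ is a sum of squares. Its $u$-invariant $u(K)$ is the supremum of
the dimensions of the anisotropic quadratic forms over $K$. It equals $4$
for totally imaginary number fields and for $p$-adic fields, by which we
mean finite extensions of $\QQ_p$.

Denote by $k((x_1,\ldots,x_n))$ the field of fractions of
$k[[x_1,\ldots,x_n]]$. A valuation argument shows that its $u$-invariant is
at least $2^nu(k)$, with equality for $n=1$. Upper bounds are much harder to
obtain. Choi, Dai, Lam and Reznick \cite{CDLR} proved that equality holds
for $k=\CC$ and $n=2$, and raised the problem of more variables. Later
Harbater, Hartmann and Krashen \cite{HHK} and Hu \cite{Hu} treated two
variables over more general fields, and Hu obtained results in three
variables. These works use Weierstrass preparation to pass to function
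fields. For $n\geq4$ we know of no finite bound in the literature. Over
number fields there is a further obstacle, since the $u$-invariant of
function fields is itself a long-standing problem, cf.\ \cite{BDM}. In this
paper we solve the problem for all $n$ over the following fields.

\begin{itheorem}\label{main}Let $k$ be a totally imaginary number field or a
$p$-adic field. For every $n\geq1$,
$$u\bigl(k((x_1,\ldots,x_n))\bigr)=2^{n+2}.$$
More generally, let $R$ be an excellent henselian local domain of dimension
$n\geq1$ with residue field $k$, and let $K$ be a finitely generated
extension of transcendence degree $m$ of its field of fractions. Then
$u(K)=2^{n+m+2}$.
\end{itheorem}

For a number field with a real place we obtain finiteness, but we determine
the value only up to a factor $4$ (Remark \ref{real}).

\subsection{}Let $\varphi$ be a quadratic form over $K$. We let its variables
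run over a finitely generated $R$-module $V$, so that its values lie in
another such module $W$. Reduction modulo the maximal ideal gives a finite
system of quadratic forms over $k$, whose smooth zeros lift by Hensel's
lemma. As in the work of Leep on $p$-adic function fields \cite{Leep},
Springer's theorem allows us to replace $k$ by an extension of odd degree.

The systems obtained in this way are singular in general. As a substitute
for nonsingularity we use a numerical condition, called
$\lambda$-regularity, which is defined in \ref{reg}. It is a semistability
condition, closely related to Derksen's $G$-stable rank \cite{Derksen}. The
arithmetic part of the proof is the following statement.

\begin{itheorem}\label{arith}Let $k$ be a totally imaginary number field or
a $p$-adic field, and let $\lambda>4$. Every $\lambda$-regular system of
quadratic forms over $k$ has a smooth zero in an extension of $k$ of odd
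degree.
\end{itheorem}

In the $p$-adic case we adapt the minimization and counting arguments of
Heath-Brown \cite{HB}. For number fields we use the circle method. For smooth
complete intersections of $r$ quadrics, the number of variables required by
Birch \cite{Birch} is quadratic in $r$. Rydin Myerson \cite{RM} made it
linear, and Kim and Yeon \cite{KY} recently reached $4r+1$ by means of the
integral inequalities of Eskin, Margulis and Mozes \cite{EMM}, see also
\cite{BGHM}. Our strategy is the same as that of Kim and Yeon. The additional
point is that the contraction estimate it requires follows from regularity
alone (Lemma \ref{contr}).

\subsection{}The geometric part of the proof consists in choosing $V$ so that
the reduced system is regular. The obvious choices fail, because $\varphi$
degenerates along its discriminant. We pass to a model on which the
discriminant has normal crossings and correct the degeneration by monomial
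ideals. We then take sections of a high twist. Each dimension divides the
constant of regularity by $2$, and all other losses can be made arbitrarily
small. This is why the final bound is sharp.

\subsection{}The paper is organized as follows. Regular systems are
introduced in section \ref{prel}, and Theorem \ref{arith} is proved in
sections \ref{padic} and \ref{global}. In section \ref{mono} we construct the
monomial ideals. Section \ref{proj} contains a criterion for the regularity
of systems of global sections on a projective scheme. The upper bound in
Theorem \ref{main} is deduced in section \ref{hens}, and section \ref{ex}
gives the example which shows that it is attained.

\setcounter{tocdepth}{1}
\tableofcontents

\section{Preliminaries}\label{prel}

\subsection{}Let $k$ be a field of characteristic zero, with algebraic
closure $\bar k$. By a \emph{pairing} we mean a bilinear map
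$B:V_1\times V_2\to W$ of finite dimensional $k$-vector spaces. A
\emph{quotient} of $B$ is a pairing induced by $B$ on quotients of $V_1$,
$V_2$ and $W$. A \emph{system} is a symmetric pairing $B:V\times V\to W$. For
a system we write $N=\dim V$, $r=\dim W$ and $Q(x)=B(x,x)$. After a choice of
bases, it is given by symmetric matrices $B_1,\ldots,B_r$, or by quadratic
forms $Q_1,\ldots,Q_r$. We set $B_\alpha=\sum\alpha_lB_l$ and
$Q_\alpha=\sum\alpha_lQ_l$. A zero $x$ of $Q$ is \emph{smooth} if
$B(x,\cdot):V\to W$ is onto.

\subsection{Regular pairings}\label{reg}
A \emph{filtration} of a finite dimensional space $V$ is a nondecreasing,
right continuous family of subspaces $F=(F_t)$, indexed by the real numbers
$t\geq0$, with $F_t=V$ for $t$ large. Its \emph{mass} is
$$|F|=\int_0^\infty\codim F_t\,dt.$$
Filtrations $F$, $G$, $H$ of $V_1$, $V_2$, $W$ are \emph{compatible} if
$B(F_s,G_t)\subset H_{s+t}$ for all $s,t\geq0$. For $\lambda>0$, we say that
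$B$ is \emph{$\lambda$-regular} if
$$\lambda\,|H|\leq|F|+|G|$$
for all compatible filtrations defined over $\bar k$.

The compatible triples in which the dimensions of all $F_t$, $G_t$, $H_t$ are
prescribed form a closed subvariety of a product of flag varieties. Hence
regularity is not affected by extensions of $k$.

\begin{lem}\label{formal}
\begin{enumerate}
\item[(1)]Quotients and direct sums of $\lambda$-regular pairings are
$\lambda$-regular.
\item[(2)]In a $\lambda$-regular system the forms $Q_1,\ldots,Q_r$ are
linearly independent, and $N\geq\lambda r$.
\end{enumerate}
\end{lem}

\begin{proof}For a quotient, take inverse images of the filtrations. For a
sum $B'\oplus B''$, intersect the filtrations with the first summands and
project them to the second ones. This gives two compatible triples whose
masses add up to the original ones.

For (2), let $G_t=V$ for all $t$, and let $F_t=V$ and $H_t=W$ for $t\geq1$.
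For $t<1$, take first $F_t=V$ and $H_t$ the span of the values of $B$, and
then $F_t=0$ and $H_t=0$.
\end{proof}

\subsection{}For a system $B$ and $g$ in ${\rm GL}_N(k)$, set
$$\omega(g)=(Q_1\circ g)\wedge\cdots\wedge(Q_r\circ g),$$
an element of the $r$-th exterior power of the space of quadratic forms. When
$k$ is $\RR$ or a $p$-adic field, we fix a norm on that exterior power and
write $\|g\|$ for the operator norm.

\begin{prop}\label{git}Let $k$ be $\RR$ or a $p$-adic field. Let $B$ be a
$\lambda$-regular system over $k$, with $\lambda$ rational, and set
$\gamma=2/\lambda$. There exists $c>0$ such that
$$\|\omega(g)\|\geq c\,|\det g|^{\gamma}$$
for all $g$ in ${\rm GL}_N(k)$ with $\|g\|\leq1$.
\end{prop}

\begin{proof}Write $\gamma=b/a$ with positive integers $a$ and $b$. By Lemma
\ref{formal}, the integer $e=bN-2ar$ is nonnegative. The vectors
$$\xi(g)=(\det g)^{-b}\,\omega(g)^{\otimes a}\otimes g^{\otimes e}$$
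form an orbit in a rational representation of ${\rm GL}_N$ on which scalars
act trivially.

Consider a one-parameter subgroup $g(x)$ over $\bar k$, with eigenvectors
$v_i$ and weights $w_i$. After multiplication by a scalar subgroup we may
assume $\min w_i=0$. Let $F_t=G_t$ be spanned by the $v_i$ with $w_i\leq t$,
and $H_t$ by the $B(v_i,v_j)$ with $w_i+w_j\leq t$. The order of
$\omega(g(x))$ at $x=0$ is the least value of $\sum_l(w_{i_l}+w_{j_l})$ over
the bases of $W$ of the form $(B(v_{i_l},v_{j_l}))_l$. This value is $|H|$,
and $|H|\leq\gamma\sum w_i$ by regularity. So $\xi(g(x))$ does not tend to $0$.

By the Hilbert-Mumford criterion \cite{GIT}, some homogeneous invariant
polynomial of positive degree does not vanish at $\xi(1)$, and it may be
chosen with coefficients in $k$. Hence $\|\xi(g)\|$ is bounded away from $0$,
which gives the result.
\end{proof}

In sections \ref{padic} and \ref{global} we assume, as we may, that $r\geq1$
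and that $\lambda>4$ is rational. Thus $\gamma=2/\lambda<1/2$.

\section{Regular systems over $p$-adic fields}\label{padic}

\subsection{}The $p$-adic case of Theorem \ref{arith} follows from the next
statement, applied over an unramified extension of large odd degree.

\begin{prop}\label{local}For every $N$ there exists $q_0$ with the following
property. If $k$ is a $p$-adic field whose residue field has $q\geq q_0$
elements, every $\lambda$-regular system in $N$ variables over $k$, with
$\lambda>4$, has a smooth zero over $k$.
\end{prop}

\begin{proof}Let $\cO$ be the ring of integers and $\pi$ a uniformizer, with
$|\pi|=q^{-1}$. For a lattice $L=g\cO^N\subset\cO^N$, let $\cQ_L$ be the
lattice of those forms $Q_\alpha$ which take integral values on $L$. Let
$a(L)$ and $b(L)$ be the lengths of $\cO^N/L$ and $\cQ_L/\cQ_{\cO^N}$. For
the norm given by the coefficients of quadratic forms,
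$\|\omega(g)\|=q^{-b(L)}\|\omega(1)\|$. By Proposition \ref{git},
$b(L)-\gamma a(L)$ is bounded above. So $2b(L)-a(L)$ tends to $-\infty$ as
$a(L)$ grows. Choose $L$ for which it is maximal, and, subject to this, for
which $a(L)$ is maximal.

A basis of $\cQ_L$ reduces to $r$ linearly independent forms on $L/\pi L$.
Suppose that $h$ independent combinations of them vanish on a subspace of
codimension $c>0$. The inverse image $L'$ of this subspace satisfies
$a(L')=a(L)+c$ and $b(L')\geq b(L)+h$, whence $2h<c$. We conclude by the next
lemma and Hensel's lemma.
\end{proof}

\begin{lem}Let $Q_1,\ldots,Q_r$ be linearly independent quadratic forms on
$\FF_q^N$. Assume that, for every subspace of $\FF_q^N$ of codimension $c>0$,
the forms $Q_\alpha$ vanishing on it make up a space of dimension at most
$(c-1)/2$. If $q$ is large in terms of $N$, the $Q_l$ have a common zero in
$\FF_q^N$ at which their differentials are independent.
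\end{lem}

\begin{proof}Implied constants depend only on $N$. We use the following
consequence of B\'ezout's theorem. On a reduced locally closed subset of
affine $r$-space, described by boundedly many polynomials of bounded degree,
there are $O(q^h)$ rational points at which the Zariski tangent space has
dimension at most $h$. Denote by $b_\alpha$ the polar form of $Q_\alpha$.

Let $U$ be a subspace of codimension $c$ and $\psi$ a nontrivial additive
character. The number of common zeros in $U$ is
$$z(U)=q^{-r}\sum_\alpha\sum_{x\in U}\psi(Q_\alpha(x)).$$
Let $\rho$ be the rank of $b_\alpha|_U$. On the radical of $b_\alpha|_U$ the
map $Q_\alpha$ is additive, and it is either zero or onto $\FF_q$. Squaring
shows that the inner sum has modulus $q^{N-c-\rho/2}$ in the first case and
vanishes in the second.

Let $Z_\rho$ be the reduced locally closed set of the $\alpha$ of rank $\rho$
which are in the first case. The radicals form a vector bundle on $Z_\rho$.
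If $x(\alpha)$ is a local section, differentiating $Q_\alpha(x(\alpha))=0$
along a tangent vector $\delta$ gives $Q_\delta(x(\alpha))=0$. So $Q_\delta$
vanishes on the radical, which has codimension $c+\rho$ in $\FF_q^N$. Hence
$Z_\rho$ has $O(q^{(c+\rho-1)/2})$ rational points if $c+\rho>0$, and it is
$\{0\}$ if $c=\rho=0$. We obtain
\begin{equation}\label{count}
z(\FF_q^N)=q^{N-r}+O(q^{N-r-1/2}),\qquad z(U)=O(q^{N-r-c/2}).
\end{equation}

A zero at which the differentials are dependent lies in the radical
$R_\alpha$ of $b_\alpha$ for some rational $\alpha\neq0$. Let $T_\alpha$ be
the tangent space at $\alpha$ to the reduced locus where the polar form has
the same rank as $b_\alpha$. It contains $\alpha$. Differentiating as above,
we see that $b_\delta$ vanishes on $R_\alpha\times R_\alpha$ for $\delta$ in
$T_\alpha$. Therefore
$$U_\alpha=\{x\in R_\alpha\mid Q_\delta(x)=0\text{ for all }\delta\in
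T_\alpha\}$$
is a subspace, also in characteristic $2$. It contains the common zeros lying
in $R_\alpha$, and its codimension $c$ is positive since $Q_\alpha\neq0$. By
assumption $\dim T_\alpha\leq(c-1)/2$, so each value of $c$ occurs for
$O(q^{(c-1)/2})$ points $\alpha$. By (\ref{count}), the differentials are
dependent at only $O(q^{N-r-1/2})$ of the common zeros.
\end{proof}

\section{Regular systems over number fields}\label{global}

\subsection{}The aim of this section is the following Hasse principle.

\begin{theorem}\label{hasse}Let $B$ be a $\lambda$-regular system over $\QQ$,
with $\lambda>4$. If $B$ has a smooth zero over $\RR$ and over every $\QQ_p$,
then it has a smooth zero over $\QQ$.
\end{theorem}

Let us first see that it implies Theorem \ref{arith} for a totally imaginary
number field $k$. Only finitely many places of $k$ have a residue field with
fewer than $q_0$ elements. By weak approximation there is an extension $k'$
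of large odd degree in which they are all inert. By Proposition \ref{local},
the system has a smooth zero at every finite place of $k'$. In particular it
has one over $\bar k$, hence at the infinite places, which are complex. Now
view $B\otimes k'$ as a system over $\QQ$. Over $\bar\QQ$ it becomes the
direct sum of its conjugates, so it is $\lambda$-regular by Lemma
\ref{formal}, and Theorem \ref{hasse} applies.

\subsection{A mean value estimate}
We assume that the matrices $B_l$ are integral, and we allow implied
constants to depend on them. For $T\geq1$ and $\beta$ in $\RR^r$, define
automorphisms of $\RR^N\times\RR^N$ by
$$a_T(x,y)=(T^{-1}x,Ty),\qquad u_\beta(x,y)=(x,y+2B_\beta x).$$
They satisfy $a_Tu_\beta=u_{T^2\beta}\,a_T$. Set
$\Lambda_P(\alpha)=a_Pu_\alpha\ZZ^{2N}$. This lattice depends only on
$\alpha$ modulo $\ZZ^r$. For a unimodular lattice $\Lambda$ in $\RR^{2N}$,
let $h_j(\Lambda)$ be the maximum of $1/\cov(L)$ over the sublattices $L$ of
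rank $j$, where $\cov$ is the covolume in the real span. Thus $h_0=h_{2N}=1$.
We set $h=\max_jh_j$.

\begin{prop}\label{mean}For every $\varepsilon>0$ and $P\geq1$,
$$\int_{[0,1]^r}h(\Lambda_P(\alpha))^\gamma\,d\alpha\ll_\varepsilon
P^{\gamma N-2r+\varepsilon}.$$
\end{prop}

\begin{proof}We deduce this from Lemma \ref{contr} below by the argument of
\cite[\S5]{EMM}. Fix $T>1$ and set $\theta=T^{\gamma N-2r}$, so that
$\theta\geq1$ by Lemma \ref{formal}. Let $\Omega\geq1$ bound the norms of
$(a_Tu_\beta)^{\pm1}$ on the exterior algebra, for $\beta$ in $[0,1]^r$.

Let $0<j<2N$. If $\Lambda$ has only one primitive sublattice of rank $j$ with
covolume at most $\Omega^2/h_j(\Lambda)$, its image computes
$h_j(a_Tu_\beta\Lambda)$ for every $\beta$. If it has two, $L$ and $L'$, the
inequality
$$\cov(L\cap L')\cov(L+L')\leq\cov(L)\cov(L')$$
gives $h_j^2\leq\Omega^4h_{j-l}h_{j+l}$ at $\Lambda$, for some $l\geq1$. In
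both cases
$$\int_{[0,1]^r}h_j(a_Tu_\beta\Lambda)^\gamma d\beta\leq
C_0\theta\,h_j(\Lambda)^\gamma+\Omega^{3\gamma}\max_{l\geq1}
\bigl(h_{j-l}(\Lambda)h_{j+l}(\Lambda)\bigr)^{\gamma/2}.$$
Set $f=\sum_{j=0}^{2N}\eta^{j(2N-j)}h_j^\gamma$, with $0<\eta<1$. The exponent
of $\eta$ at $j$ exceeds the mean of its values at $j\pm l$ by $l^2$. Hence,
if $2N\eta\,\Omega^{3\gamma}\leq1$,
$$\int_{[0,1]^r}f(a_Tu_\beta\Lambda)\,d\beta\leq(C_0+1)\,\theta f(\Lambda).$$
Since $a_Tu_\beta\Lambda_P(\alpha)=\Lambda_{TP}(\alpha+P^{-2}\beta)$, the
integral of $f(\Lambda_P(\alpha))$ over $\RR^r/\ZZ^r$ is multiplied by at
most $(C_0+1)\theta$ when $P$ is replaced by $TP$. It remains to choose $T$
with $T^\varepsilon\geq C_0+1$ and to iterate.
\end{proof}

\begin{lem}\label{contr}There exists $C_0\geq1$ such that, for every $T\geq1$,
every $j$ and every nonzero decomposable vector $\xi$ in
$\bigwedge^j\RR^{2N}$,
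$$\int_{[0,1]^r}\|a_Tu_\beta\xi\|^{-\gamma}\,d\beta\leq
C_0\,T^{\gamma N-2r}\,\|\xi\|^{-\gamma}.$$
\end{lem}

\begin{proof}Set $\xi_\beta=a_Tu_\beta\xi$ and let $\Pi=\Pi_\beta$ be the
orthogonal projection onto the subspace defined by $\xi_\beta$. Let
$J(\beta)$ be the $r$-dimensional Jacobian of the map
$\beta\mapsto(\beta,\Pi_\beta)$, for the Hilbert-Schmidt norm $\|\cdot\|_2$
on matrices. The coordinates of this map are rational functions of bounded
degree, of absolute value at most $1$ on $[0,1]^r$. By the area formula and
B\'ezout's theorem, applied to each choice of $r$ coordinates, the integral
of $J$ over $[0,1]^r$ is bounded independently of $T$ and $\xi$. So it is
enough to prove
\begin{equation}\label{pointwise}
\bigl(\|\xi\|/\|\xi_\beta\|\bigr)^\gamma\ll T^{\gamma N-2r}J(\beta).
\end{equation}

Let $p_1,p_2:\RR^{2N}\to\RR^N$ be the two projections, and set
\begin{align*}
X&=p_1\Pi p_1^*,&X'&=T^{-4}+(1-T^{-4})X,\\
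Y&=p_2(1-\Pi)p_2^*,&Y'&=T^{-4}+(1-T^{-4})Y.
\end{align*}
These symmetric matrices lie between $0$ and $1$, and $X'$ and $Y'$ are
definite. By simultaneous diagonalization we may write $X'=gDg^*$ and
$Y'=gD^{-1}g^*$, where $D$ is diagonal with entries $d_i>0$. Then
$gg^*\leq(X'+Y')/2\leq1$, so $\|g\|\leq1$.

We compute $\|a_T^{-1}\xi_\beta\|^2/\|\xi_\beta\|^2$ in two ways. It is the
determinant of the compression of $a_T^{-2}$ to the image of $\Pi$, which is
$T^{4N-2j}\det X'$. Since $\det a_T=1$, it is also the determinant of the
compression of $a_T^2$ to the kernel of $\Pi$, which is $T^{2j}\det Y'$. We
have $\|\xi\|\ll\|u_\beta\xi\|=\|a_T^{-1}\xi_\beta\|$, so multiplying the two
expressions gives
\begin{equation}\label{one}
\|\xi\|/\|\xi_\beta\|\ll T^N(\det X'\det Y')^{1/4}=T^N|\det g|.
\end{equation}

On the other hand $\xi_{\beta+\delta}=u_{T^2\delta}\,\xi_\beta$. Hence the
derivative $d\Pi(\delta)$ is the sum of $2T^2(1-\Pi)p_2^*B_\delta p_1\Pi$ and
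its transpose, and $\|d\Pi(\delta)\|_2^2=8T^4\tr(YB_\delta XB_\delta)$. It
follows that
\begin{align*}
\|\delta\|^2+\|d\Pi(\delta)\|_2^2&\gg T^4\tr(Y'B_\delta X'B_\delta)\\
&=T^4\sum_{i,l}\frac{d_l}{d_i}\,(g^*B_\delta g)_{il}^2
\ \geq\ T^4\|g^*B_\delta g\|_2^2,
\end{align*}
where the last step uses the symmetry of $g^*B_\delta g$. Comparing the
determinants of these quadratic forms in $\delta$ and using Proposition
\ref{git}, we get
$$J(\beta)\gg T^{2r}\|\omega(g)\|\gg T^{2r}|\det g|^\gamma.$$
Together with (\ref{one}) this proves (\ref{pointwise}).
\end{proof}

\subsection{The circle method}
Assume $B$ has a smooth real zero. Let $w\geq0$ be a $C^\infty$ function with
compact support, positive at that zero, such that $B(x,\cdot)$ is onto for
all $x$ in the support. Write $e(t)=\exp(2\pi it)$ and
$$S_P(\alpha)=P^{-N}\sum_{x\in\ZZ^N}w(x/P)\,e(Q_\alpha(x)).$$
Let $|\cdot|$ be the maximum norm, and let $n(\Lambda)$ be the number of
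$v$ in $\Lambda$ with $|v|<1$. Weyl differencing and Poisson summation give
\begin{equation}\label{weyl}
P^N|S_P(\alpha)|^2\ll\sum_{v\in\Lambda_P(\alpha)}(1+|v|)^{-2N-1}\ll
n(\Lambda_P(\alpha))\ll h(\Lambda_P(\alpha)).
\end{equation}
Here the second bound holds because a cube of side $1/2$ contains at most
$n(\Lambda)$ lattice points, and the third follows from Minkowski's theorem
on successive minima. By Proposition \ref{mean},
\begin{equation}\label{moment}
\int_{\RR^r/\ZZ^r}|S_P(\alpha)|^{2\gamma}d\alpha\ll_\varepsilon
P^{-2r+\varepsilon}.
\end{equation}

Let $\cA=(\QQ/\ZZ)^r\times\RR^r$, with the product of counting measure and
Lebesgue measure. The \emph{height} of $(a/q,\beta)$, where $q$ is the exact
denominator, is $q(1+|\beta|)$. The set $\cA_T$ of points of height less than
$T$ has measure $O(T^{r+1})$. Define $\iota_P:\cA\to\RR^r/\ZZ^r$ by
$\iota_P(a/q,\beta)=a/q+P^{-2}\beta$.

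\begin{lem}\label{minor}Let $P$ be large and $1\leq U\leq P^{1/3}$. If
$|S_P(\alpha)|\geq1/U$, then $\alpha$ is the image under $\iota_P$ of a point
of height $O(U^{2r})$.
\end{lem}

\begin{proof}This is Birch's argument \cite{Birch}. By (\ref{weyl}),
$n(\Lambda_P(\alpha))\gg P^NU^{-2}$. By Davenport's shrinking lemma
\cite[Lemma 12.6]{Dav}, for $1\leq X\leq P$ the number of $x$ in $\ZZ^N$ with
$|x|<X$ and with $2B_\alpha x$ within $XP^{-2}$ of $\ZZ^N$ is
$$\gg(X/P)^N\,n(\Lambda_P(\alpha))\gg X^NU^{-2}.$$
Since there is a smooth real zero, some $r\times r$ minor $\Delta(x)$ of the
matrix $(2B_1x,\ldots,2B_rx)$ is a nonzero polynomial. It has $O(X^{N-1})$
integral zeros with $|x|<X$. So, if $X$ is a large constant times $U^2$, one
of our vectors has $\Delta(x)\neq0$. Then $q=|\Delta(x)|$ is $O(X^r)$, and by
Cramer's rule $q\alpha$ is within $O(X^rP^{-2})$ of $\ZZ^r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hasse}]Define a function on $\cA$ by
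$$\Phi(a/q,\beta)=q^{-N}\sum_{x\bmod q}e(Q_a(x)/q)\cdot
\int_{\RR^N}w(x)\,e(Q_\beta(x))\,dx.$$
Fix a large constant $C$, let $T$ tend to infinity and set $P=T^C$. The map
$\iota_P$ is injective on $\cA_{2T}$, and approximation by Riemann sums gives
$S_P\circ\iota_P=\Phi+O(T/P)$ on that set. By Lemma \ref{minor},
$|S_P|<T^{-1/(4r)}$ outside $\iota_P(\cA_T)$. By (\ref{moment}) and since
$2\gamma<1$, there exists $\sigma>0$ such that
$$P^{2r}\int_{\alpha\notin\iota_P(\cA_T)}|S_P(\alpha)|\,d\alpha\ll
T^{-\sigma}.$$
In particular the integral of $|\Phi|$ over $\cA_{2T}\setminus\cA_T$ is
$O(T^{-\sigma}+T^{r+2}/P)$. Hence $\Phi$ is integrable on $\cA$, and
$$P^{2r-N}\sum_{x\in\ZZ^N,\ Q(x)=0}w(x/P)=
P^{2r}\int_{\RR^r/\ZZ^r}S_P(\alpha)\,d\alpha\longrightarrow\int_\cA\Phi.$$

The limit is the product of the singular series and the singular integral,
and both converge absolutely. The first is the absolutely convergent product
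of the $p$-adic densities of zeros, which are positive by Hensel's lemma. The
second is, by Fourier inversion, the value at $0$ of the density of
$Q_*(w\,dx)$, and it is positive as well. So for large $P$ there is an
integral zero $x$ with $w(x/P)>0$. It is smooth by the choice of $w$.
\end{proof}

\section{Attaching monomial ideals to diagonal forms}\label{mono}

\subsection{Balanced patterns}
Fix monomials $z^{\epsilon_1},\ldots,z^{\epsilon_\nu}$ in a polynomial ring
over $\QQ$, with all exponents in $\{0,1\}$. For a $\nu$-tuple
$I=(I_1,\ldots,I_\nu)$ of monomial ideals we set
$$W(I)=\sum_iz^{\epsilon_i}I_i^2.$$
We call $I$ a \emph{pattern} if all the $I_i$ are nonzero. If $I'$ is a tuple
of monomial ideals with $I'_i\subset I_i$, we write
$\dim I/I'=\sum_i\dim I_i/I'_i$. A pattern $I$ is \emph{$\mu$-balanced} if
$$\mu\dim W(I)/W(I')\leq\dim I/I'$$
for every such $I'$ with $\dim I/I'$ finite. When there are no variables, the
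only pattern is $\nu$-balanced, since $W(I')=0$ forces all $I'_i$ to be $0$.

\begin{lem}\label{dummy}If $I$ is $\mu$-balanced and $x$ is a new variable,
then the pattern $I[x]$ is $\mu/2$-balanced.
\end{lem}

\begin{proof}Write $I'=\bigoplus_ux^uI'(u)$. The coefficient of $x^w$ in
$W(I')$ contains $W(I'(\lfloor w/2\rfloor))$. Now sum over $w$.
\end{proof}

\begin{prop}\label{borel}Let $I$ be a $\mu$-balanced pattern in the variables
$z_1,\ldots,z_e$. Extend its ideals to $A=\bar k[[z_1,\ldots,z_e]]$ and let
$\gn$ be the maximal ideal of $A$. For every $l$, the system
$$B(y,y')=\sum_iz^{\epsilon_i}y_iy'_i$$
on $\bigoplus_iI_i/\gn^lI_i$, with values in $W(I)/\gn^lW(I)$, is
$\mu$-regular.
\end{prop}

\begin{proof}The following operations preserve the pairing: multiplying one
argument and the value by a unit of $A/\gn^l$; multiplying $y_i$ by a scalar
and $y'_i$ by its inverse; rescaling the variables $z_j$, and correcting
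$y_i$ by the factor by which $z^{\epsilon_i}$ is rescaled. They generate a
connected solvable algebraic group, which acts on the projective variety of
compatible triples $(F,G,H)$ with prescribed dimensions. By Borel's fixed
point theorem it is enough to consider fixed triples. For these, $F_t$ and
$G_t$ are images of direct sums of monomial ideals, and $H_t$ is the image of
a monomial ideal.

For a monomial $v$ in one of the summands $I_i$, let $f(v)$ and $g(v)$ be the
first times at which its class belongs to $F_t$ and $G_t$. If $v$ and $v'$
lie in the same summand, then by symmetry $z^{\epsilon_i}vv'$ belongs to $H_t$
as soon as $t\geq f(v)+g(v')$ or $t\geq f(v')+g(v)$. The monomials with
$f(v)+g(v)\leq t$ form a tuple of ideals $I^t$, and it follows that $W(I^t)$
maps into $H_t$. Hence $\mu\codim H_t\leq\dim I/I^t$. Integrating over $t$
gives $\mu|H|\leq|F|+|G|$.
\end{proof}

\subsection{}Let the variables be $z_1,\ldots,z_s$. For a subset $C$ of the
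indices, we denote by $I_C$ the pattern in the variables $z_j$, $j\in C$,
obtained by setting the other variables equal to $1$, both in $I$ and in the
monomials $z^{\epsilon_i}$.

\begin{prop}\label{pattern}Let $0<\theta<\nu$. There exists a pattern $I$
such that $I_C$ is $2^{-|C|}\theta$-balanced for every subset $C$ of
$\{1,\ldots,s\}$.
\end{prop}

\begin{proof}Choose $\nu=\theta_0>\theta_1>\cdots>\theta_s>\theta$. Start with
the unit ideals and treat the subsets $C$ in order of increasing cardinality,
so as to make $I_C$ balanced with constant $2^{-|C|}\theta_{|C|}$. There is
nothing to do for $C=\emptyset$. For $C\neq\emptyset$, the next lemma gives a
suitable pattern $I'$ of finite codimension in $I_C$. Replace $I_i$ by its
intersection with the ideal generated by $I'_i$. This turns $I_C$ into $I'$,
and it does not change $I_{C_1}$ when $C_1$ does not contain $C$.
\end{proof}

\begin{lem}Let $I$ be a pattern in variables indexed by a set $C$ with
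$c\geq1$ elements, and let $0<\mu<\mu'$. Assume that $I_{C\setminus J}$ is
$2^{|J|}\mu'$-balanced for every nonempty $J\subset C$. Then $I$ contains a
$\mu$-balanced pattern of finite codimension.
\end{lem}

\begin{proof}We shall show that $\mu\dim W(I)/W(I')-\dim I/I'$ tends to
$-\infty$ as $\dim I/I'$ grows. It then has a maximum, and any $I'$ attaining
the maximum is $\mu$-balanced.

Let $T$ be an integer such that $T/2-1$ exceeds all exponents in the minimal
generators of the $I_i$. Say that a monomial of $W(I)\setminus W(I')$ has type
$J$ if $J$ is the set of indices at which its exponent is at least $T$. At
most $T^c$ monomials have type $\emptyset$.

Let $J\neq\emptyset$, let $w$ in $\NN^J$ have all entries at least $T$, and
set $u_j=\lfloor(w_j-1)/2\rfloor$. The coefficient of $z^u$ in $I_i$, an
ideal in the remaining variables, is $(I_i)_{C\setminus J}$. Let $I''_i$ be
the subideal spanned by the coefficient of $z^u$ in $I'_i$ and by the
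monomials of $(I_i)_{C\setminus J}$ having an exponent at least $T$. Since
$2u_j+1\leq w_j$, the monomials of type $J$ with exponents $w$ on $J$ give
distinct monomials of $W(I_{C\setminus J})\setminus W(I'')$. Their number is
therefore at most $(2^{|J|}\mu')^{-1}\dim I_{C\setminus J}/I''$.

Each $u$ comes from at most $2^{|J|}$ values of $w$. So $\mu'$ times the
number of monomials of type $J$ is at most the number of pairs $(i,z^a)$,
with $z^a\in I_i\setminus I'_i$, such that
$$a_j\geq T/2-1\ \text{ for }j\in J,\qquad a_j<T\ \text{ for }j\notin J.$$
A given pair satisfies this for at most one $J$, unless some $a_j$ lies in
$[T/2-1,T)$, and for at most $2^c$ sets $J$ in any case. Now average over
values $T_1<\cdots<T_l$ of $T$ for which these intervals are disjoint. We get
$$\mu'\bigl(\dim W(I)/W(I')-T_l^c\bigr)\leq
\Bigl(1+\frac{c\,2^c}{l}\Bigr)\dim I/I'.$$
This proves our claim, once $l$ is fixed with $\mu(1+c\,2^c/l)<\mu'$.
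\end{proof}

\section{Local regularity implies global regularity}\label{proj}

\subsection{}Let $S$ be a polynomial ring over $\bar k$ with its standard
grading. Let $M$ and $E$ be finitely generated graded $S$-modules and let
$B:M\times M\to E$ be a symmetric $S$-bilinear map of degree zero. We assume
that $M$ is generated by $M_0$ and that $E$ is generated by $B(M_0,M_0)$. For
a finite subscheme $\Sigma$ of $\Proj S$, restriction of the associated
sheaves to $\Sigma$ gives a system $B_\Sigma$ over $\bar k$.

\begin{theorem}\label{lg}Let $h_1,\ldots,h_d$ be linear forms such that
$M/(h_1,\ldots,h_d)M$ has finite length. Assume that, for $0\leq j\leq d$,
the system $B_\Sigma$ is $2^j\lambda_0$-regular for every finite subscheme
$\Sigma$ of $\{h_1=\cdots=h_j=0\}$. Let $0<\lambda<\lambda_0$ and
$\kappa\geq0$. Then the pairing $M_a\times M_b\to E_{a+b}$ is
$\lambda$-regular for all sufficiently large $a$ and $b$ with
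$|a-b|\leq\kappa$.
\end{theorem}

\begin{proof}We argue by induction on $d$. If $d=0$, the spaces are zero in
large degree. Let $d\geq1$ and fix $\lambda<\lambda'<\lambda_0$. Constants
below do not depend on $a$, $b$ or the filtrations. For compatible
filtrations $F$, $G$, $H$ of $M_a$, $M_b$, $E_{a+b}$, let $\tau(H)$ be the
first time at which $H_t=E_{a+b}$. We first prove that, for $a$ and $b$
large,
\begin{equation}\label{defect}
\lambda'|H|\leq|F|+|G|+C_1\tau(H).
\end{equation}

Set $\bar M=M/h_1M$ and $\bar E=E/h_1E$. Let $F^i_t$ be the image in
$\bar M_{a-i}$ of $\{v\in M_{a-i}\mid h_1^iv\in F_t\}$, and define $G^j$ and
$H^l$ in the same way. Since
$$\bar M_{a-i}/F^i_t\simeq(h_1^iM_{a-i}+F_t)/(h_1^{i+1}M_{a-i-1}+F_t),$$
we have $|F|=\sum_i|F^i|$, and likewise for $G$ and $H$. The triple
$(F^i,G^j,H^{i+j})$ is compatible. The induction hypothesis applies to
$\bar M$ and $\bar E$ with $2\lambda_0$, $2\lambda'$ and $\kappa+1$, and gives
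$$2\lambda'|H^l|\leq|F^{\lfloor l/2\rfloor}|+|G^{\lceil l/2\rceil}|$$
whenever $a+b-l$ exceeds some constant. For the other values of $l$ we use
$|H^l|\leq\tau(H)\dim\bar E_{a+b-l}$. Each $F^i$ and each $G^j$ is used at
most twice, so summation gives (\ref{defect}).

Suppose now that $\lambda|H|>|F|+|G|$. After rescaling time we may assume
$\tau(H)=1$, so that $|H|\geq1$. By (\ref{defect}), $|F|+|G|+|H|\leq C_2$.
Fix an integer $e$ with $C_2/e+2^{-e}C_1<\lambda'-\lambda$. For some
$\delta=2^{-i}$, with $e<i\leq2e$, we have
$$\int_{\delta/2}^\delta(\codim F_t+\codim G_t)\,dt\leq C_2/e.$$
Let $F^-$, $G^-$, $H^-$ agree with $F$, $G$, $H$ for $t<\delta$ and be the
whole spaces for $t\geq\delta$. Set
$$F^+_t=F_{t+\delta/2},\qquad G^+_t=G_{t+\delta/2},\qquad
H^+_t=H_{t+\delta}.$$
Both triples are compatible. To the first we apply (\ref{defect}), with
$\tau(H^-)=\delta$. The codimensions of $F^+_0$, $G^+_0$ and $H^+_0$ are at
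most $2^{2e+1}C_2$, so the next lemma applies to the second. Adding the two
inequalities, we get
$$\lambda'|H|\leq|F|+|G|+C_2/e+2^{-e}C_1<\lambda|H|+(\lambda'-\lambda),$$
which contradicts $|H|\geq1$.
\end{proof}

\begin{lem}Assume that all the systems $B_\Sigma$ are $\lambda_0$-regular,
and let $c\geq0$. For $a$ and $b$ sufficiently large, one has
$\lambda_0|H|\leq|F|+|G|$ for all compatible filtrations of $M_a$, $M_b$,
$E_{a+b}$ such that $F_0$, $G_0$ and $H_0$ have codimension at most $c$.
\end{lem}

\begin{proof}We use a known fact on apolarity, cf.\ \cite{BB}. Let $\ell$ be
a linear form on $S_{a+b}$ such that the bilinear form $\ell(ss')$ on
$S_a\times S_b$ has rank at most $\rho$, with $a,b>\rho$. Then $\ell$ vanishes
on the ideal of a finite scheme of length at most $\rho$.

Indeed, let $J$ be the largest homogeneous ideal with $\ell(J_{a+b})=0$. Then
$\dim(S/J)_a\leq\rho$. By Macaulay's bound \cite[4.2.10]{BH}, the Hilbert
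function of $S/J$ does not increase from degree $a$ on. So it takes the same
value $\rho'$ at $i$ and $i+1$, for some $i$ between $a$ and $a+\rho$. By
Macaulay's bound and Gotzmann's persistence theorem \cite[4.3.3]{BH}, the
ideal generated by $J_i$ has codimension $\rho'$ in all degrees $\geq i$. It
defines a scheme of length $\rho'$. Since $i\geq\rho'$, it agrees in those
degrees with the saturated ideal of that scheme.

Now let $\alpha$ be a linear form on $E_{a+b}$ vanishing on $H_0$. Then
$\alpha\circ B$ vanishes on $F_0\times G_0$, so it has rank at most $2c$.
Apply the above to $\ell(s)=\alpha(sB(v,v'))$, where $v$ and $v'$ run over a
basis of $M_0$ and $\alpha$ over a basis of the annihilator of $H_0$. Taking
the union of the resulting schemes, we get a scheme $\Sigma$ of bounded
length whose saturated ideal $\ga$ satisfies $(\ga E)_{a+b}\subset H_0$.

We have $(S/\ga)_i=H^0(\cO_\Sigma(i))$ as soon as $i$ is at least the length
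of $\Sigma$. Use fixed finite presentations of $M$ and $E$, and a
trivialization of $\cO_\Sigma(1)$. They show that, for $a$ and $b$ large
independently of $\Sigma$, the pairing
$$(M/\ga M)_a\times(M/\ga M)_b\longrightarrow(E/\ga E)_{a+b}$$
is isomorphic to $B_\Sigma$. Passing to the images of the filtrations in this
quotient preserves $|H|$ and does not increase $|F|$ or $|G|$.
\end{proof}

\section{Quadratic forms over henselian rings}\label{hens}

\subsection{}We can now prove the upper bound in Theorem \ref{main}. It
follows from Theorem \ref{arith} and the next statement, with $\mu=4$.

\begin{theorem}\label{transfer}Let $k$ be a field of characteristic zero and
$\mu>0$. Assume that, for every $\lambda>\mu$, every $\lambda$-regular system
over $k$ has a smooth zero in an extension of odd degree. Let $R$ be an
excellent henselian local domain of dimension $n\geq1$ with residue field
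$k$, and let $K$ be a finitely generated extension of transcendence degree
$m$ of its field of fractions. Then every quadratic form over $K$ in more
than $2^{n+m}\mu$ variables is isotropic.
\end{theorem}

The proof occupies the rest of this section. Let $\gm$ be the maximal ideal
of $R$ and set $d=n+m$. We may assume that the form is
$\varphi=\sum_{i=1}^\nu f_iy_i^2$, with $f_i$ in $K^\times$. Fix
$$\mu<\lambda<\lambda_0<2^{-d}\nu.$$

\subsection{The model}\label{model}
By resolution of singularities and principalization for excellent schemes of
characteristic zero \cite{Hironaka}, \cite{Temkin}, there exist a regular
integral projective $R$-scheme $Y$ with function field $K$ and a strict
normal crossings divisor $D_1+\cdots+D_s$ on $Y$ with the following
properties. The support of $Z=Y\otimes_Rk$ is a union of components $D_j$,
and
$${\rm div}(f_i)=\sum_j\epsilon_{ij}D_j+2\Delta_i,$$
with $\epsilon_{ij}\in\{0,1\}$ and $\Delta_i$ a divisor. The closed points of
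$Y$ lie on $Z$. Their local rings have dimension $d$ by the dimension
formula.

Let $I$ be the pattern given by Proposition \ref{pattern} for
$\theta=2^d\lambda_0$. To a monomial ideal we attach the sum of the ideal
sheaves $\cO_Y(-\sum a_jD_j)$ over its monomials $z^a$. Let $\cI_i$ and $\cW$
be the sheaves attached to $I_i$ and $W(I)$, and set
$$\cV=\bigoplus_i\cI_i\cdot\cO_Y(\Delta_i)\subset K^\nu.$$
The formula $B(y,y')=\sum f_iy_iy'_i$ defines a surjection
$\cV\otimes\cV\to\cW$. Fix a projective embedding of $Y$ over $R$, and
consider the finitely generated $R$-modules
$$V=H^0(Y,\cV(e)),\qquad W=H^0(Y,\cW(2e)).$$

\begin{prop}\label{red}For $e$ large, the system induced by $B$ on $V/\gm V$,
with values in $W/\gm W$, is $\lambda$-regular.
\end{prop}

\begin{proof}By Serre's vanishing theorem, for $e$ large these two spaces are
the spaces of sections of $\cV(e)|_Z$ and $\cW(2e)|_Z$. Let
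$\bar Z=Z\otimes\bar k$ and fix $e_0$ large. Let $M$ be the graded module
with $M_a=H^0(\bar Z,\cV(e_0+a)|_{\bar Z})$ for $a\geq0$. It is generated by
$M_0$. Let $E$ be the graded module generated by $B(M_0,M_0)$. In large degree
$a$ it equals $H^0(\bar Z,\cW(2e_0+a)|_{\bar Z})$. So it is enough to check
the hypotheses of Theorem \ref{lg}.

The intersections of components $D_j$ which are contained in $Z$ are smooth
projective $k$-schemes of dimension less than $d$. By Bertini's theorem there
are linear forms $h_1,\ldots,h_d$ over $k$ such that, for every $j$, the
linear space $\{h_1=\cdots=h_j=0\}$ meets each of them transversally in
codimension $j$, or not at all. In particular the $h_j$ have no common zero
on $Z$. Lift the $h_j$ to $R$.

Let $y$ be a closed point of $\bar Z$ at which $h_1,\ldots,h_j$ vanish, and
let $C$ index the components of the divisor through its image in $Y$. Local
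equations of these components and of the $j$ hyperplanes form part of a
regular system of parameters of $Y$. By Cohen's theorem, the completed local
ring of $\bar Z\cap\{h_1=\cdots=h_j=0\}$ at $y$ is thus a quotient of a power
series ring over $\bar k$ in $d-j$ variables, which include the $z_l$,
$l\in C$.

If $g_i$ is a local generator of $\cO_Y(\Delta_i)$, then $f_ig_i^2$ is a unit
times $\prod_{l\in C}z_l^{\epsilon_{il}}$, and units of the power series ring
are squares. Hence, for a finite subscheme $\Sigma$ of
$\{h_1=\cdots=h_j=0\}$ supported at $y$, the system $B_\Sigma$ is a quotient
of one of the systems of Proposition \ref{borel}, for the pattern $I_C$ with
$d-j-|C|$ new variables. By Lemma \ref{dummy}, that pattern is balanced with
constant $2^{j-d}\theta=2^j\lambda_0$. We conclude by Proposition \ref{borel}
and Lemma \ref{formal}, which also covers schemes $\Sigma$ with several
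points.
\end{proof}

\subsection{Lifting a smooth zero}
Fix $e$ as in Proposition \ref{red}, with $W\neq0$. By assumption, the reduced
system has a smooth zero over an extension $k'$ of odd degree. Let $R'$ be the
finite \'etale local $R$-algebra with residue field $k'$. It is henselian. Set
$V'=V\otimes_RR'$ and $W'=W\otimes_RR'$, and lift the zero to $y_0$ in $V'$.

By Nakayama's lemma there are $v_1,\ldots,v_r$ in $V'$ such that the elements
$w_l=2B(y_0,v_l)$ generate $W'$. Write
$$B(y_0,y_0)=\sum_lc_lw_l,\qquad B(v_i,v_j)=\sum_lc_{ijl}w_l,$$
with $c_l$ in $\gm R'$ and $c_{ijl}$ in $R'$. By Hensel's lemma the equations
$$c_l+t_l+\sum_{i,j}c_{ijl}t_it_j=0,\qquad1\leq l\leq r,$$
have a solution with all $t_l$ in $\gm R'$. The vector $y=y_0+\sum t_lv_l$
satisfies $B(y,y)=0$, and $B(y,V')=W'$ by Nakayama's lemma again.

Trivializing $\cO_Y(1)$ at the generic point, we view $y$ as a zero of
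$\varphi$ over the \'etale $K$-algebra $K\otimes_RR'$. Since $W$ contains a
nonzero element of $K$, the equality $B(y,V')=W'$ shows that $y$ is nonzero
in every factor of this algebra. One of the factors is a field of odd degree
over $K$. By Springer's theorem on extensions of odd degree
\cite[Ch.~VII]{Lam}, $\varphi$ is isotropic over $K$. This proves Theorem
\ref{transfer}.\qed

\section{An example: Pfister forms}\label{ex}

\subsection{}It remains to recall the classical construction which gives the
lower bound in Theorem \ref{main}. Let $Y$ be a regular projective model of
$K$ as in \ref{model}, let $y$ be a closed point, and let $z_1,\ldots,z_d$ be
a regular system of parameters at $y$. The residue field $k(y)$ is a number
field or a $p$-adic field, so it carries a quaternion division algebra
$(\bar a,\bar b)$. Lift $\bar a$ and $\bar b$ to units $a$ and $b$ at $y$, and
consider
$$\langle1,-a\rangle\otimes\langle1,-b\rangle\otimes\langle1,-z_1\rangle
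\otimes\cdots\otimes\langle1,-z_d\rangle.$$
The parameters define a valuation of $K$ with value group $\ZZ^d$ and residue
field $k(y)$. Up to sign, all the residue forms are the norm form of
$(\bar a,\bar b)$, which is anisotropic. So this form of dimension $2^{d+2}$
is anisotropic, and the proof of Theorem \ref{main} is complete.

The same norm form shows that the condition $\lambda>4$ in Theorem
\ref{arith} cannot be weakened. It is $4$-regular by Proposition \ref{borel},
and it stays anisotropic in every extension of odd degree.

\begin{remark}\label{real}Let $k$ be a number field with a real place and let
$K=k((x_1,\ldots,x_n))$. Following Elman and Lam, one then defines $u(K)$
using only the forms which are torsion in the Witt ring. The above example,
with a quaternion algebra split at the real places, gives $u(K)\geq2^{n+2}$.
The general inequality $u(K)\leq4\,u(K(\sqrt{-1}))$, see \cite[\S37]{EKM},
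and Theorem \ref{main} give $u(K)\leq2^{n+4}$. We have not determined the
exact value in this case.
\end{remark}

\end{document}
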